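\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Pid}{\Pr\nolimits_{\mathrm{id}}}

\begin{document}
\title{Six Feistel Rounds Are Indifferentiable\\ from a Random Permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many Feistel rounds are needed to build an invertible random permutation from public random functions, in the sense of indifferentiability. Five rounds are known to be too few and eight are known to suffice. A proof for six rounds appeared in 2008 but was later shown to be incorrect. We prove that six rounds do suffice, which determines the minimum. Our simulator runs in polynomial time, and a distinguisher making $q$ queries has advantage at most $\poly(q)/2^n$, where $2n$ is the block length. As a consequence, six calls to a random oracle give an ideal cipher. The polynomials have very large degree, so the result is asymptotic.
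\end{abstract}

\section{Introduction}
The \emph{Feistel construction} turns functions on $n$-bit strings into a permutation of $2n$-bit strings. If the round functions are random and secret, four rounds are indistinguishable from an invertible random permutation \cite{LR}. If they are public, the appropriate notion is \emph{indifferentiability} \cite{MRH}. It asks for a simulator that, given a random permutation, produces round functions which appear to explain it. The simulator does not see the queries that the distinguisher makes to the permutation.

The problem arises in comparing the random oracle model with the ideal cipher model. An ideal cipher yields a random oracle \cite{CDMP}, and the Feistel construction is the standard candidate for the other direction. Coron, Patarin and Seurin \cite{CPS} showed that five rounds are not enough and proposed a simulator for six. Holenstein, K\"unzler and Tessaro \cite{HKT} broke that simulator and proved that fourteen rounds suffice; see also \cite{CHKPST}. The number was lowered to ten by Dachman-Soled, Katz and Thiruvengadam \cite{DKT} and by Dai and Steinberger \cite{DS10}, and then to eight by Dai and Steinberger \cite{DS8}. To our knowledge, the cases of six and seven rounds have remained open.

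We prove that six rounds are indifferentiable from a random permutation. The construction is therefore indifferentiable exactly when it has at least six rounds. Our simulator first works out the consequences of a query symbolically, with a formal variable for each value that has not been chosen. It searches for the hidden permutation queries that could interfere and includes them. Only then does it choose values, by solving a system of equations. The main step of the proof shows that this system is triangular.

A weaker notion, \emph{public} indifferentiability, lets the simulator see the distinguisher's permutation queries. Mandal, Patarin and Seurin \cite{MPS} proved that six rounds achieve it. The difficulty in the present problem comes from the queries that the simulator cannot see. For the iterated Even--Mansour cipher with equal round keys, the exact number of rounds needed for indifferentiability was found in \cite{DSST}.

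Section~\ref{sec:prelim} states the problem and reviews earlier simulators. Section~\ref{sec:main} presents the results, which are proved in Sections~\ref{sec:six} and~\ref{sec:min} and the appendices. Section~\ref{sec:conclusion} concludes.

\section{Preliminaries}\label{sec:prelim}
\subsection{Problem Statement}
Let $N=2^n$, and write $+$ for bitwise exclusive or. For functions $F=(F_1,\dots,F_r)$ from $\{0,1\}^n$ to itself, the $r$-round Feistel permutation is $\Psi_r^F(x_0,x_1)=(x_r,x_{r+1})$, where
\begin{equation}\label{eq:rec}
x_{i-1}+x_{i+1}=F_i(x_i),\qquad 1\le i\le r.
\end{equation}

A distinguisher $D$ makes at most $q$ queries in total to a permutation, its inverse, and $r$ functions, and then outputs a bit. It is computationally unbounded, so we may assume that it is deterministic. In the \emph{real world}, the oracles are $\Psi_r^F$ and $F$, where the $F_i$ are independent and uniformly random. In the \emph{ideal world}, the permutation is a uniformly random $P$, and function queries are answered by a stateful randomized simulator $S$. The simulator can query $P$ and $P^{-1}$, but it does not see the queries of $D$ to them. The advantage is
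\[
\mathrm{Adv}(D,S)=\bigl|\Pr[D^{\Psi_r^F,F}=1]-\Pr[D^{P,S^P}=1]\bigr|.
\]
We say that $\Psi_r$ is \emph{indifferentiable} from a random permutation if there is a simulator which, given $n$ and $q$, runs in time $\poly(q,n)$ and makes the advantage of every $D$ negligible whenever $q$ is polynomial in $n$.

\subsection{Review of Existing Simulators}
Existing simulators watch for partial evaluations of \eqref{eq:rec} and complete them, adapting two function values so that each evaluation agrees with $P$. They fail if a value to be adapted has already been fixed.

The following situation shows why this is hard to prevent with six rounds. Suppose that two evaluations $e$ and $d$ share $x_2$. The evaluations through $(x_3^e,x_4^d)$ and $(x_3^d,x_4^e)$ then also share their second-round input, and their fifth-round inputs are
\begin{equation}\label{eq:cross}
x_5^d+x_1^e+x_1^d\qquad\text{and}\qquad x_5^e+x_1^e+x_1^d.
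\end{equation}
A distinguisher can arrange this and compute \eqref{eq:cross} using only $F_1$, $F_6$ and the permutation. It can thus ask for $F_5$ on evaluations that the simulator has not yet encountered.

Several of our ingredients come from earlier work. Completing evaluations and testing for exclusive-or relations among known values go back to \cite{CPS}. Completing every pair of third- and fourth-round queries is the strategy of \cite{MPS}. Collecting related evaluations before assigning values is done in \cite{DS8}. Our comparison of the two worlds uses the coefficients H technique \cite{Pat}, and plays the role of the randomness mapping in \cite{HKT}. Symbolic methods were used in \cite{RAAB} to find indifferentiability attacks.

\section{Main Results}\label{sec:main}
\subsection{Six Rounds}
\begin{theorem}\label{thm:six}
There are a polynomial $p$ and a simulator $S$, running in time $\poly(q,n)$, such that every distinguisher $D$ making at most $q$ queries against the six-round Feistel construction satisfies
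\[
\mathrm{Adv}(D,S)\le p(q)/2^n.
\]
\end{theorem}
\begin{proof}
See Section~\ref{sec:six}.
\end{proof}

\begin{remark}
We have not optimized $p$, and the estimates below give it a degree in the thousands. The bound says nothing at practical block lengths. For eight rounds, the bound $O(q^8/2^n)$ of \cite{DS8} remains far stronger.
\end{remark}

\begin{remark}
The simulator uses $q$ only in one size test. Removing the test gives a simulator that does not depend on $q$ and runs in polynomial time except with negligible probability, as in the definition of \cite{HKT}.
\end{remark}

\subsection{Minimum Number of Rounds}
Together with the five-round attack of \cite{CPS}, Theorem~\ref{thm:six} settles every number of rounds.

\begin{theorem}\label{thm:min}
The construction $\Psi_r$ is indifferentiable from a random permutation if and only if $r\ge6$.
\end{theorem}
\begin{proof}
See Section~\ref{sec:min}.
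\end{proof}

\subsection{Relation to the Ideal Cipher Model}
\begin{corollary}
Let $G$ be a random oracle with $n$-bit outputs. The six-round Feistel cipher whose $i$-th round function under key $k$ is $G(k,i,\cdot)$ is indifferentiable from an ideal cipher, with advantage at most $q\,p(q)/2^n$.
\end{corollary}
\begin{proof}
Run an independent copy of $S$ for each key. In both worlds, the systems for different keys are independent and identically distributed. At most $q$ keys are used. Replace the systems one at a time, in the order in which their keys first appear, and apply Theorem~\ref{thm:six} to each replacement.
\end{proof}

\section{Proof of Theorem~\ref{thm:six}}\label{sec:six}
Write $\Psi^F=\Psi_6^F$. A quantity is \emph{small} if it is at most $\poly(q)/N$, for a polynomial independent of $n$ and $D$. We may assume that $N$ exceeds any fixed polynomial in $q$, since the theorem is otherwise trivial. The substitution $i\mapsto7-i$ reverses the construction and exchanges left and right. We call the result of applying it to a definition or argument the \emph{mirror image}.

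\subsection{Tables and Their Closure}
An \emph{expression} is the sum of a constant in $\{0,1\}^n$ and finitely many formal variables, with coefficients modulo 2. A variable \emph{occurs} in an expression if its coefficient is 1.

A \emph{table} $T=(T_1,\dots,T_6)$ consists of six finite partial functions from expressions to expressions. An element $x$ of the domain of $T_i$ is an \emph{$i$-entry}, and $T_i(x)$ is its \emph{value}. Entries of different rounds count as different, and $|T|$ is the number of entries. The 3-entries and 4-entries are the \emph{middle entries}. A table without variables is \emph{concrete}.

To create a \emph{free} $i$-entry $x$ is to add $x$ with a new variable $z_i(x)$ as its value. We call $z_i(x)$ an \emph{$i$-variable}. It is a single symbol, so the variables of $x$ do not occur in it.

The \emph{terms} of $T$ are its entries and their values. Let $\Sigma(T)$ be the set of sums of at most eight terms. Then $|\Sigma(T)|\le(2|T|+1)^8$.

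A \emph{chain} of $T$ is a tuple $(x_0,\dots,x_7)$ such that $x_i$ is an $i$-entry and $x_{i-1}+x_{i+1}=T_i(x_i)$ for $1\le i\le6$. Its left and right \emph{sides} are $(x_0,x_1)$ and $(x_6,x_7)$. Any two consecutive coordinates determine the chain, and all coordinates lie in $\Sigma(T)$. A \emph{seed} is one of the following:
\begin{itemize}
\item a pair consisting of a 3-entry and a 4-entry;
\item entries $x_1,x_2,x_3$ with $x_1+x_3=T_2(x_2)$;
\item entries $x_4,x_5,x_6$ with $x_4+x_6=T_5(x_5)$.
\end{itemize}
A table is \emph{closed} if every seed lies on a chain. The \emph{closure} $\cl(T)$ is obtained as follows. While some seed lies on no chain, choose one by a fixed rule and extend it outward to a chain, creating each missing entry as a free entry.

\begin{lemma}\label{lem:closure}
If $|T|=t$, this process stops, and $\cl(T)$ has at most $9t^6$ chains and at most $37t^6$ entries.
\end{lemma}
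\begin{proof}
Appendix~\ref{app:closure} contains the proof.
\end{proof}

An \emph{assignment} $\nu$ gives a constant value to each variable, and hence to each expression. Let $Z$ be a set of constants containing 0. We call $\nu$ \emph{$Z$-generic} for $T$ if it maps no nonconstant member of $\Sigma(T)$ into $Z$. When $Z=\{0\}$ we simply say \emph{generic}. A nonconstant expression is uniformly distributed under a uniform assignment, so
\begin{equation}\label{eq:generic}
\Pr_\nu[\nu\text{ is not $Z$-generic}]\le|\Sigma(T)|\,|Z|/N.
\end{equation}
A generic $\nu$ maps no nonzero member of $\Sigma(T)$ to zero. It therefore produces a concrete table $\nu(T)$ whose entries, seeds and chains correspond bijectively to those of $T$.

Given round functions $F$, the \emph{true assignment} $\nu_F$ is defined, in the order in which the variables were created, by
\[
\nu_F(z_i(x))=F_i(\nu_F(x)).
\]

\subsection{Safe Tables and Models}
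A \emph{record} of a permutation $P$ is a tuple $r=(x_0^r,x_1^r,x_6^r,x_7^r)$ with $P(x_0^r,x_1^r)=(x_6^r,x_7^r)$. Either side determines the record. A concrete table $E$ \emph{agrees} with $P$ if the two sides of each of its chains form a record. These records are \emph{complete} in $E$, and all other records are \emph{open}.

\begin{definition}
A table $T$ \emph{exposes} a record $r$ from the left if $x_0^r,x_1^r\in\Sigma(T)$ and at least one of the following holds.
\begin{itemize}
\item (E1) $x_6^r$ is a 6-entry.
\item (E2) There is a record $d\ne r$ such that $x_6^d=x_6^r$, $x_7^d+x_7^r\in\Sigma(T)$, and $x_1^d$ is a 1-entry.
\end{itemize}
Exposure from the right is the mirror image. A concrete table is \emph{safe} for $P$ if it is closed, it agrees with $P$, and every record that it exposes is complete.
\end{definition}

The exposed records can be listed with at most $2|\Sigma(T)|^3$ queries, by trying all constant members of $\Sigma(T)$. The empty table is safe.

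Let $E$ be safe. We call its entries \emph{old}. Take an open record and run the recursion \eqref{eq:rec} from its left side, using $E$. The values $x_1,x_2,x_3$ cannot all be old, since they would form a seed and the record would be complete. If $x_1$ and $x_2$ are old, then $x_0=x_2+E_1(x_1)$ and $x_1$ lie in $\Sigma(E)$. In that case $x_6$ is not old, by safety and (E1).

An open record has \emph{type L} if $x_1,x_2$ are old. It has \emph{type R} if $x_6,x_5$, computed from the right side, are old. Otherwise it has \emph{type C}. By the previous paragraph, the types are mutually exclusive.

For a finite set $H$ of open records, the \emph{model} $M=M(E,H)$ extends $E$ by a chain for each record of $H$. We first create the free entries listed below, reusing any that have already been created.
\[
\begin{array}{c|l|l}
\text{type}&\text{free entries}&\text{adapted entries}\\ \hline
\mathrm L& x_3=x_1+E_2(x_2),\ \ x_6 & x_4=x_2+z_3(x_3),\ \ x_5=x_7+z_6(x_6)\\
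\mathrm R& x_4=x_6+E_5(x_5),\ \ x_1 & x_3=x_5+z_4(x_4),\ \ x_2=x_0+z_1(x_1)\\
\mathrm C& \text{each of $x_1,x_6$ that is not old,} & x_3=x_1+z_2(x_2),\ \ x_4=x_6+z_5(x_5)\\
& x_2=x_0+M_1(x_1),\ \ x_5=x_7+M_6(x_6)&
\end{array}
\]
By the definition of the types, none of these free entries is old. We then add each \emph{adapted} entry $x_i$, with value $x_{i-1}+x_{i+1}$.

This causes no conflict. An adapted 4-entry is nonconstant, whereas all old and free 4-entries are constant. Its variable and its constant part specify $(x_2,x_3)$ or $(x_5,x_6)$, and these determine the record. An adapted 5-entry is also nonconstant. Every nonconstant 5-entry has the form $x_7+z_6(x_6)$, which determines its record. Rounds 3 and 2 are the mirror image. Thus, if $M$ has $v$ variables,
\begin{equation}\label{eq:model}
|M(E,H)|=|E|+v+2|H|.
\end{equation}
The chain of a record depends only on that record and $E$. Hence $H\subseteq H'$ implies $M(E,H)\subseteq M(E,H')$.

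\subsection{The Simulator}
Let $\cC$ be a set of chains of a table. A chain $c\in\cC$ is \emph{removable on the right} if $x_5^c$ and $x_6^c$ are free entries, and their variables $z_5(x_5^c)$ and $z_6(x_6^c)$ occur neither in $x_0^c,\dots,x_5^c$ nor in any other chain of $\cC$. These two variables are the \emph{pivots} of $c$. Removability on the left is the mirror image.

Put $B=37(6q)^6$. The simulator keeps a safe table $E$, initially empty. It answers a query for $F_i(x)$ as follows, making all unspecified choices by fixed rules.
\begin{enumerate}
\item Set $H=\emptyset$.
\item If $|E|>B$ or $|H|>B$, abort. Form $M(E,H)$ and create $x$ as a free $i$-entry if it is absent. Let $T$ be the closure of the result. Call a chain of $T$ \emph{pending} if it is neither a chain of $E$ nor the chain of a record in $H$.
\item If a pending chain has a side consisting of two constants, query the record with that side, add it to $H$, and return to Step~2. Otherwise, list the records exposed by $T$. If one of them is open in $E$ and is not in $H$, add it to $H$ and return to Step~2.
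\item Starting from the set of all $m$ pending chains, repeatedly delete a chain that is removable from the remaining set. Abort if the set cannot be emptied in this way. Name the chains $c_m,\dots,c_1$ in order of deletion.
\item Give independent uniform values to all variables other than the pivots. Then treat $c_1,\dots,c_m$ in turn. If $c_j$ was removed on the right, evaluate its coordinates $x_0,\dots,x_5$, query $P(x_0,x_1)=(x_6,x_7)$, and give its pivots the values $x_4+x_6$ and $x_5+x_7$. If it was removed on the left, do the mirror image. Let $\nu$ be the resulting assignment.
\item Abort if $\nu$ is not generic for $T$, or if $\nu(T)$ is not safe. Otherwise set $E=\nu(T)$ and return $E_i(x)$.
\end{enumerate}

A record added in the first part of Step~3 is open and outside $H$, because a side determines a chain. Step~5 is well defined because the pivots of $c_j$ do not occur in $c_1,\dots,c_{j-1}$, nor in the six coordinates of $c_j$ that are evaluated. Given the sampled values, it finds the unique assignment under which the sides of every pending chain form a record. The table $E$ only grows, so the answers are consistent.

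By the size test and Lemma~\ref{lem:closure}, every table $T$ has polynomial size, and Step~2 is run at most $B+2$ times per query. Hence the simulator makes $\poly(q)$ queries and runs in time $\poly(q,n)$.

The next lemma gives a condition under which Step~4 succeeds. Call a table $T$ \emph{orderable} if its middle entries have a linear order with the following property and its mirror image: whenever a 4-entry $\beta$ comes after the 3-entries $\alpha,\alpha'$ and the 4-entry $\beta'$,
\begin{equation}\label{eq:order}
\alpha+T_4(\beta)\ne\alpha'+T_4(\beta').
\end{equation}

\begin{lemma}\label{lem:peel}
Let $E$ be safe and let $T$ be formed as in Step~2. If $M(E,H)$ is orderable, then every nonempty set of pending chains has a removable member.
\end{lemma}
\begin{proof}
Appendix~\ref{app:peel} contains the proof.
\end{proof}

\subsection{Aborts in Step 6}
The \emph{log} is the set of records queried so far by $D$ or $S$. The \emph{transcript} lists all permutation queries with their answers, and all values sampled in Step~5. It determines the run. Given the transcript, $P$ is uniform among the permutations consistent with the log. So each half of the answer to a new query takes any given value with probability at most $2/N$.

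\begin{lemma}\label{lem:late}
In the ideal world, the probability of an abort in Step~6 is small.
\end{lemma}
\begin{proof}
Fix the transcript at the start of some execution of Step~5. Let $\Lambda$ be the log, and let $Z$ be the set of sums of at most two coordinates of records in $\Lambda$. Suppose that $T$ has $v$ variables, and consider a $Z$-generic assignment $\nu$.

Under $\nu$, the pending chains have distinct left sides and distinct right sides. By Step~3, each of these sides has a nonconstant coordinate, so its image is not a side of a record in $\Lambda$. Therefore Step~5 produces $\nu$ with probability at least
\[
N^{-(v-2m)}\cdot N^{-2m}=N^{-v}.
\]
By \eqref{eq:generic}, the outcome of Step~5 is $Z$-generic except with small probability.

Condition on such an outcome. Then $E'=\nu(T)$ is closed and agrees with $P$. Fix $x_0,x_1\in\Sigma(E')$, and let $r$ be the record with this left side. We show that the probability that $r$ is open in $E'$ and exposed by $E'$ from the left is small.

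Suppose that $r$ has not been queried. Except with small probability, $x_6^r$ is neither an entry of $E'$ nor a coordinate of a queried record. Then (E1) fails. Each of the at most $|\Sigma(E')|$ candidates $d$ in (E2) is also unqueried, so $x_1^d$ is an entry with small probability.

Suppose instead that $r$ has been queried and is open in $E'$. Then $r\in\Lambda\setminus H$, and $r$ is open in $E$. The values $x_0,x_1$ lie in $Z$ and are images of members of $\Sigma(T)$. These members must be constant, so $x_0,x_1\in\Sigma(T)$. Since Step~3 has ended, $T$ does not expose $r$. Thus $x_6^r$ is not a 6-entry of $T$, and by $Z$-genericity it is not a 6-entry of $E'$. So (E1) fails, and each candidate $d$ in (E2) is open in $E'$.

If such a $d$ is unqueried, $x_1^d$ is an entry with small probability. Otherwise $d\in\Lambda$. Then $x_7^d+x_7^r\in Z\cap\Sigma(E')$, and so $x_7^d+x_7^r\in\Sigma(T)$. Since $T$ does not expose $r$, the value $x_1^d$ is not a 1-entry of $T$. By $Z$-genericity it is not a 1-entry of $E'$.

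A union bound over $x_0,x_1$, the two directions, and the at most $q$ calls completes the proof.
\end{proof}

\subsection{Comparison with the Real World}
In the \emph{hybrid world}, the permutation is $\Psi^F$, and Step~5 uses the values of $\nu_F$ in place of uniform samples. The simulator is otherwise unchanged. The whole run is determined by $F$.

If $E\subseteq F$ at the start of a call, then $\nu_F$ maps every entry of $T$ and its value to an input and the corresponding output of $F$. For free entries this is the definition of $\nu_F$. For adapted entries it holds because the members of $H$ are records of $\Psi^F$. Thus $\nu_F$ makes the sides of every pending chain a record, and Step~5 produces $\nu=\nu_F$. By induction, $E\subseteq F$ throughout. Until an abort, $D$ therefore sees exactly what it sees in the real world with the same $F$.

We regard a run as stopping at an abort. Call a transcript \emph{regular} if it has positive ideal-world probability and ends either with the output of $D$ or with an abort in Step~2 or Step~4. Write $\Pid$ for ideal-world probability.

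\begin{lemma}\label{lem:count}
There is a small $\delta$ such that every regular transcript $\tau$ has a set $\cF_\tau$ of round functions with the following properties.
\begin{itemize}
\item (a) For each $F\in\cF_\tau$, the hybrid run has transcript $\tau$. In particular, the sets $\cF_\tau$ are disjoint.
\item (b) $\Pr[F\in\cF_\tau]\ge(1-\delta)\Pid[\tau]$.
\item (c) If $\tau$ ends in Step~4 and $F\in\cF_\tau$, then $\nu_F$ maps distinct entries of the last model $M(E,H)$ to distinct entries.
\end{itemize}
\end{lemma}
\begin{proof}
Let $E$ be the simulator's table at the end of $\tau$. It is safe. Let $k$ be its number of chains, and let $O$ be the set of logged records that are open in $E$. Every complete record has been queried, so the log has $k+|O|$ members.

Consider a successful call whose table $T$ has $v$ variables. By \eqref{eq:model}, it adds $v+2|H|$ entries. It also adds $|H|+m$ chains and samples $v-2m$ values. Summing over the calls shows that $\tau$ contains $|E|-2k$ sampled values. Hence, for a small $\delta_1$,
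\begin{equation}\label{eq:ideal}
\Pid[\tau]=N^{-(|E|-2k)}\prod_{j=0}^{k+|O|-1}\frac1{N^2-j}\le(1+\delta_1)N^{-|E|-2|O|}.
\end{equation}

Let $M^*=M(E,O)$, and let $v^*$ be its number of variables. Define $\cF_\tau$ as the set of all $F$ that extend $\nu(M^*)$ for some $\nu$ that is generic for $M^*$. If $F$ extends $\nu(M^*)$, induction on the order of creation gives $\nu=\nu_F$. Different assignments therefore give disjoint events. By \eqref{eq:generic} and \eqref{eq:model}, for a small $\delta_2$,
\[
\Pr[F\in\cF_\tau]\ge(1-\delta_2)N^{v^*}N^{-(|E|+v^*+2|O|)}=(1-\delta_2)N^{-|E|-2|O|}.
\]
Together with \eqref{eq:ideal}, this proves (b).

For $F\in\cF_\tau$, every logged record is a record of $\Psi^F$. Moreover, $F$ extends the table produced by each successful call in $\tau$, so the assignment of that call is the true assignment. The hybrid run thus reproduces $\tau$ step by step, which proves (a). Finally, $H\subseteq O$, so $M(E,H)\subseteq M^*$. Since $\nu_F$ is generic for $M^*$, (c) follows.
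\end{proof}

\subsection{Aborts in Steps 2 and 4}
Given $F$, let $W_0$ be the concrete table of all points of $F$ used when $D$ runs in the real world, including those used to evaluate $\Psi^F$ and its inverse. Then $|W_0|\le6q$. Call $F$ \emph{good} if $\nu_F$ is generic for $\cl(W_0)$ and the table
\[
W=\nu_F(\cl(W_0))
\]
is orderable and safe for $\Psi^F$. By Lemma~\ref{lem:closure}, $W$ then has at most $B$ entries and at most $B$ chains.

\begin{lemma}\label{lem:good}
The probability that $F$ is not good is small.
\end{lemma}
\begin{proof}
Appendix~\ref{app:good} contains the proof.
\end{proof}

Consider a hybrid run with a good $F$. We claim that, at all times, $E\subseteq W$ and every record of $H$ is complete in $W$.

Assume this at some execution of Step~2. Then $\nu_F$ maps $M(E,H)$ into $W$. The queried entry $x$ belongs to $W_0$, because $D$ has so far seen its real-world view. In each closure step, the image of the chosen seed is a seed of $W$, and so lies on a chain of $W$. It follows that $\nu_F$ maps all of $T$ into $W$, and maps chains to chains.

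A record added in the first part of Step~3 is therefore complete in $W$. Also, constant entries of $T$ are entries of $W$, and constant members of $\Sigma(T)$ belong to $\Sigma(W)$. So a record exposed by $T$ is exposed by $W$, and it is complete in $W$ by safety. Finally, the table set in Step~6 is $\nu_F(T)\subseteq W$. This proves the claim.

The claim shows that the run does not abort in Step~2. If $\nu_F$ keeps the entries of $M(E,H)$ distinct, the order of $W$ induces an order on the middle entries of $M(E,H)$. This order satisfies \eqref{eq:order} and its mirror image, because equal expressions have equal images. By Lemma~\ref{lem:peel}, Step~4 then succeeds.

Consequently, if a regular transcript $\tau$ ends in an abort, parts (a) and (c) of Lemma~\ref{lem:count} show that $\cF_\tau$ contains no good $F$. Summing part (b) over these transcripts gives
\begin{equation}\label{eq:early}
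(1-\delta)\,\Pid[\text{abort in Step 2 or 4}]\le\Pr[F\text{ is not good}].
\end{equation}

\subsection{The Distinguishing Advantage}
Let $\eta$ be the ideal-world probability of any abort. It is small by Lemma~\ref{lem:late}, Lemma~\ref{lem:good} and \eqref{eq:early}. Suppose that a regular transcript $\tau$ ends with output $b$. Then $D$ outputs $b$ in the real world for every $F\in\cF_\tau$. By Lemma~\ref{lem:count},
\[
\Pr[D^{\Psi^F,F}=b]\ge(1-\delta)\bigl(\Pr[D^{P,S^P}=b]-\eta\bigr),\qquad b\in\{0,1\}.
\]
Applying this to both values of $b$ gives $\mathrm{Adv}(D,S)\le\delta+\eta$. This proves Theorem~\ref{thm:six}.

\section{Proof of Theorem~\ref{thm:min}}\label{sec:min}
\subsection{Achievability}
Suppose that $\Psi_r$ is indifferentiable. To simulate $r+1$ rounds, sample $F_{r+1}$ lazily, and run the $r$-round simulator on the permutation obtained from $P$ by undoing the last round. That permutation is uniform and independent of $F_{r+1}$. A distinguisher for $r+1$ rounds thus becomes one for $r$ rounds, with the same advantage and no more queries, by sampling $F_{r+1}$ itself. Hence $\Psi_{r+1}$ is indifferentiable, and Theorem~\ref{thm:six} covers every $r\ge6$.

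\subsection{Converse}
By the same monotonicity, it is enough to exclude $r=5$. We recall the attack of \cite{CPS}. Choose $x_3\ne x_3'$ and $x_4$, and put $x_4'=x_4+F_3(x_3)+F_3(x_3')$. Use function queries to compute the four evaluations through $\{x_3,x_3'\}\times\{x_4,x_4'\}$. Output 1 if $x_4'\ne x_4$ and all four evaluations agree with the permutation oracle. In the real world this happens with probability $1-1/N$.

Among the four evaluations, the inputs to each of rounds 2, 3 and 4 are equal in pairs. So the four values $x_1$ sum to zero, and so do the four values $x_5$. In the ideal world, output 1 means that $D$ and $S$ have found four distinct input-output pairs of $P$ with these two properties. The last of the four to be queried must return a prescribed half. With $Q$ permutation queries in total, this has probability $O(Q^4/N)$, which is negligible for every polynomial-time simulator.

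\section{Conclusion}\label{section-conclusion}\label{sec:conclusion}
We have shown that six is the minimum number of Feistel rounds for indifferentiability from a random permutation. Two facts make the simulation possible. The closure of a table has polynomial size. Also, every hidden query that could obstruct its completion can be found from sums of a bounded number of known values. It remains open whether six rounds admit a security bound and a simulator cost comparable to those known for eight.

\appendices
\section{Proof of Lemma~\ref{lem:closure}}\label{app:closure}
Call the entries of the starting table \emph{initial}, and write $T$ for the current table. Let $V_0$ be the set of expressions that use only variables of the starting table. Let $V_1$ be the set of expressions that may also use new 3-variables and 4-variables. We prove the following statement and its mirror image by induction on the steps.
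\begin{quote}
$(*)$ Every new 3-entry equals $x_5+T_4(x_4)$, where $x_5$ is an initial 5-entry and $x_4$ is a 4-entry in $V_0$.
\end{quote}
These statements imply that all middle entries lie in $V_1$. Note also that, between steps, every new entry lies on a chain.

A 3-entry is created only from a seed $(x_4,x_5,x_6)$ that lies on no chain, and it then equals $x_5+T_4(x_4)$. We have $x_6=x_4+T_5(x_5)$.

Suppose that $x_6$ is initial. Then $T_5(x_5)\in V_1$, so $x_5$ is initial and $x_4\in V_0$, as required.

Otherwise $x_6$ lies on a chain with coordinates $x_3',x_4',x_5'$, and
\[
T_5(x_5)+T_5(x_5')=x_4+x_4'\in V_1.
\]
Here $x_5\ne x_5'$, since equality would put the seed on that chain. A new 5-variable on the left could therefore not cancel. So $x_5$ and $x_5'$ are both initial, and $x_4+x_4'\in V_0$.

It remains to show that $x_4'\in V_0$. This is clear if $x_4'$ is initial. If it is not, the 3-entry $x_3'=x_5'+z_4(x_4')$ is new. By the induction hypothesis it equals $x_5''+T_4(x_4'')$, with $x_5''$ initial and $x_4''\in V_0$. Comparing new variables gives $x_4'=x_4''$. This proves $(*)$.

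By the mirror image of $(*)$, a new 4-entry has the form $x_2+T_3(x_3)$ with $x_2$ initial. It lies in $V_0$ only if $x_3$ is initial too. So at most $t+t^2$ of the 4-entries lie in $V_0$. By $(*)$, the number of 3-entries is at most $t+t(t+t^2)\le3t^3$, and the same holds for 4-entries. There are thus never more than $9t^6$ chains. Each step adds at least one chain and at most four entries, and the lemma follows.

\section{Proof of Lemma~\ref{lem:peel}}\label{app:peel}
Write $M=M(E,H)$, and let $\cC$ be a nonempty set of pending chains. The middle entries of $\cC$ are those of its chains.

\subsection{A Sufficient Condition}
A chain $c\in\cC$ is removable on the right if $y=x_5^c$ has the following two properties.
\begin{itemize}
\item (R1) No other chain of $\cC$ has 5-entry $y$.
\item (R2) The entry $y$ is free, and $z_5(y)$ occurs in no middle entry of $\cC$ and in no value of such an entry.
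\end{itemize}
Indeed, each coordinate of a chain is a sum of some of its middle entries and some of its six values. In rounds 1, 2, 5 and 6, a value is a constant, the entry's own variable, or an adapted value. An adapted value in these rounds is a constant plus a 3-variable or a 4-variable. Hence, among all coordinates of chains in $\cC$, the variable $z_5(y)$ occurs only in $x_6^c$.

In particular, $x_6^c$ is nonconstant and lies on no other chain of $\cC$. All 6-entries present before the closure are constant, so $x_6^c$ is a free entry created during the closure. The closure computes new entries only from existing entries and from values in rounds 2 to 5. Thus $z_6(x_6^c)$ occurs in no entry and in no other value. Within $\cC$ it occurs only in $x_7^c$, so $c$ is removable.

The mirror images of (R1) and (R2), for $y=x_2^c$, give removability on the left.

\subsection{The Entries of the Model}
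A middle entry of $M$ that is not old has the type of a record $r$ on whose chain it lies. The entries and their values are as follows.
\[
\begin{array}{c|l|l|l|l}
\text{type}&\text{3-entry }\alpha&M_3(\alpha)&\text{4-entry }\beta&M_4(\beta)\\ \hline
\mathrm L&x_3^r&z_3(x_3^r)&x_2^r+z_3(x_3^r)&x_3^r+x_7^r+z_6(x_6^r)\\
\mathrm R&x_5^r+z_4(x_4^r)&x_4^r+x_0^r+z_1(x_1^r)&x_4^r&z_4(x_4^r)\\
\mathrm C&x_1^r+z_2(x_2^r)&x_2^r+x_6^r+z_5(x_5^r)&x_6^r+z_5(x_5^r)&x_5^r+x_1^r+z_2(x_2^r)
\end{array}
\]
For type L, $x_2^r$ is old and $x_3^r$ is a sum of two terms of $E$. Type R is the mirror image. The chain through $\alpha$ and $\beta$ has
\[
x_2=M_3(\alpha)+\beta,\qquad x_5=\alpha+M_4(\beta).
\]
We use two facts and their mirror images.
\begin{itemize}
\item (F1) Every 5-entry of $M$ is a constant, or a constant plus a 6-variable. Any 5-entry of $T$ that is not of this form is therefore free, and its variable does not occur in $M$.
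\item (F2) Consider a set of chains whose middle entries are in $M$. Suppose that the last of these entries, in the order of $M$, is a 4-entry $\beta$. Then a chain of the set through $\beta$ shares its 5-entry with no other chain of the set. For a chain with a different 4-entry, this is \eqref{eq:order}. For a chain with the same 4-entry, it holds because $(x_4,x_5)$ determines the chain.
\end{itemize}

\subsection{Finding a Removable Chain}
We distinguish four cases. In each, we assume that the earlier cases do not apply.

\smallskip
\emph{Case 1: some middle entry of $\cC$ is not in $M$.}
Take the one created last. By symmetry, let it be a 4-entry $\beta$, and let $c\in\cC$ pass through it. The variable $z_4(\beta)$ occurs in no middle entry of $\cC$, and among the values of these entries it occurs only in that of $\beta$. So $y=x_3^c+z_4(\beta)$ satisfies (R1). The entry $y$ was created after $\beta$. It is therefore free, and its variable is newer than all middle entries of $\cC$ and their values. This gives (R2).

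\smallskip
\emph{Case 2: some chain of $\cC$ has exactly one middle entry of type C.}
Apply (F2) to the set of all such chains in $\cC$. Up to symmetry, we obtain a chain whose 5-entry $y$ is not shared within this set. Exactly one 2-variable occurs in $y$. In the 5-entry of a chain of $\cC$ outside the set, the number of 2-variables is zero or two. Thus (R1) holds, and (F1) gives (R2).

\smallskip
\emph{Case 3: some chain of $\cC$ has two middle entries of type C.}
Let $U$ be the set of type C records in $H$ that supply a middle entry to $\cC$. Consider both middle entries of every record in $U$, and take the last in the order of $M$. By symmetry, let it be $x_4^a$, with $a\in U$. We apply (F2) to the chains of the records in $U$ together with the chains of $\cC$ that have type C entries.

Suppose first that no chain of $\cC$ passes through $x_4^a$. Then some $c\in\cC$ passes through $x_3^a$. By (F2), $x_5^a\ne x_5^d$ for every other $d\in U$. So, among the middle entries of $\cC$ and their values, $z_5(x_5^a)$ occurs only in $M_3(x_3^a)$. It therefore occurs in $x_2^c$. A chain of $\cC$ with the same 2-entry must also pass through $x_3^a$, and so equals $c$. By the mirror image of (F1), $c$ is removable on the left.

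Now suppose that some $c\in\cC$ passes through $x_4^a$. Its 3-entry is $x_3^e$ for some $e\in U$, and $e\ne a$ because $c$ is pending. Its 5-entry is
\[
y=x_5^a+x_1^a+x_1^e+z_2(x_2^a)+z_2(x_2^e).
\]
By (F2), $y$ differs from $x_5^d$ for every $d\in U$. It also differs from the 5-entry of every other chain of $\cC$ with type C entries. If $x_2^a\ne x_2^e$, then $y$ contains 2-variables, whereas the 5-entries of the remaining chains of $\cC$ do not. In that case (R1) holds, and (F1) gives (R2).

Assume therefore that $x_2^a=x_2^e$. Then $x_1^a$ and $x_1^e$ are old, since an entry $x_0+z_1(x_1)$ determines its record. We have
\begin{equation}\label{eq:y}
y=x_7^a+M_6(x_6^a)+x_1^a+x_1^e.
\end{equation}
We claim that $y$ is not old, and that $y\ne\alpha+M_4(\beta)$ whenever $\alpha$ and $\beta$ are middle entries of $M$ and neither has type C.

Suppose that $y=\alpha+M_4(\beta)$. No 4-variable occurs in \eqref{eq:y}. So if one of $\alpha,\beta$ has type R, then both do, with $\alpha=x_3^r$ and $\beta=x_4^r$ for a single record $r$. In that event $y=x_5^r$ is old. Otherwise $\alpha$ is old or of type L, and hence is a sum of at most two terms of $E$. The claim can thus fail only in the following two ways.
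\begin{itemize}
\item Either $y$ is old, or $y=\alpha+M_4(\beta)$ with $\alpha$ old or of type L and $\beta$ old. Then $y$ is a sum of at most three terms of $E$. By \eqref{eq:y}, $x_6^a$ is old and
\[
x_7^a=y+E_6(x_6^a)+x_1^a+x_1^e\in\Sigma(E).
\]
Since $x_1^a$ is old, $E$ exposes $a$ from the right by the mirror image of (E1).
\item $y=\alpha+M_4(\beta)$, where $\alpha$ is old or of type L and $\beta=x_4^r$ for a record $r$ of type L. Comparison with \eqref{eq:y} gives $x_6^a=x_6^r$ and
\[
x_7^a+x_7^r=\alpha+x_3^r+x_1^a+x_1^e\in\Sigma(E).
\]
Since $x_0^r,x_1^r\in\Sigma(E)$ and $x_1^a$ is old, $E$ exposes $r$ from the left by (E2), with $d=a$.
\end{itemize}
Both contradict safety, because $a$ and $r$ are open. This proves the claim.

The claim gives (R1). It also shows that $y$ is free, because an adapted 5-entry lies on the chain of a type L record. Finally, $z_5(y)$ could occur in a middle entry of $\cC$ or in its value only if $y=x_5^d$ for some $d\in U$. This was excluded above, so (R2) holds.

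\smallskip
\emph{Case 4: every middle entry of $\cC$ is old or of type L or R.}
Suppose that some $c\in\cC$ has 3-entry $x_3^r$, with $r$ of type R. Let $\beta$ be its 4-entry. Its 2-entry is
\[
y=x_0^r+z_1(x_1^r)+x_4^r+\beta.
\]
We claim that no other chain of $T$ whose middle entries $\alpha',\beta'$ are old or of type L or R has 2-entry $y$.

Suppose that there is such a chain. Since $z_1(x_1^r)$ occurs in $y$, we must have $\alpha'=x_3^d$ for a type R record $d$ with $x_1^d=x_1^r$. Here $d\ne r$, because $(x_2,x_3)$ determines the chain. It follows that
\[
x_0^r+x_0^d=x_4^r+x_4^d+\beta+\beta'.
\]
The constant part of each of the four summands on the right is a sum of at most two terms of $E$. Hence $x_0^r+x_0^d\in\Sigma(E)$. Also $x_6^r,x_7^r\in\Sigma(E)$, and $x_6^d$ is old. So $E$ exposes $r$ from the right by the mirror image of (E2), which contradicts safety.

Thus $y$ is not shared within $\cC$. It is not adapted, because an adapted 2-entry lies on the chain of a type R record and $c$ is pending. It is not old, because it is nonconstant. So $y$ is free. No 2-variable occurs in the middle entries of $\cC$ or in their values, and hence $c$ is removable on the left. The mirror image of this argument applies if some chain of $\cC$ has a 4-entry of type L.

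In the remaining situation, every 3-entry of $\cC$ is old or of type L, and every 4-entry is old or of type R. All of these entries are constant. A pending chain cannot have two old middle entries, because $E$ is closed. By symmetry, take $c\in\cC$ whose 3-entry $\alpha$ has type L, and let $\beta$ be its 4-entry. Its 2-entry $z_3(\alpha)+\beta$ determines $\alpha$ and $\beta$, so it is not shared within $\cC$. By the mirror image of (F1), $c$ is removable on the left. This completes the proof.

\section{Proof of Lemma~\ref{lem:good}}\label{app:good}
Reveal $F$ one point at a time. First reveal the points of $W_0$, in the order in which the real-world run uses them. Then reveal the points needed to compute $\nu_F$ on $\cl(W_0)$. At most $B$ points are revealed.

Fix $W_0$, and suppose that $\cl(W_0)$ has $v$ variables. A given generic assignment equals $\nu_F$ exactly when $F$ takes prescribed values at $v$ distinct points outside $W_0$. This has probability $N^{-v}$. By \eqref{eq:generic}, $\nu_F$ is generic except with small probability. In that case $W$ is the table of revealed points. It is closed and agrees with $\Psi^F$.

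Order the middle entries by the time at which they were revealed. A violation of \eqref{eq:order} means that the newly revealed value $F_4(\beta)$ equals $\alpha+\alpha'+F_4(\beta')$ for earlier entries $\alpha,\alpha',\beta'$. Together with the mirror event, this has probability at most $B^4/N$.

For safety, condition on $W$. The values of $F$ at all other points are independent and uniform. Fix $x_0,x_1\in\Sigma(W)$ that do not form the left side of a chain of $W$, and evaluate $\Psi^F(x_0,x_1)$. Since $W$ is closed, one of $x_1,x_2,x_3$ is unrevealed. Whenever $x_i$ is unrevealed, $x_{i+1}$ is uniform, and so it is also unrevealed except with small probability. Hence, except with small probability, $x_6$ is not a 6-entry of $W$, and $x_5+\sigma$ is not a 5-entry of $W$ for any $\sigma\in\Sigma(W)$. In particular, (E1) fails.

A candidate $d$ in (E2) has fifth-round input $x_5+\sigma$ for some nonzero $\sigma\in\Sigma(W)$. This point is still unrevealed. Evaluating $d$ backward, the same argument shows that $x_1^d$ is a 1-entry of $W$ with small probability. A union bound over $x_0,x_1,\sigma$ and the two directions shows that $W$ is safe except with small probability.

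\end{document}
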